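# Collisions of solitons in the inverse φ⁴ theory. A proof of inelasticity at every speed

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study collisions of the pulse solitons of the inverse Ginzburg–Landau (G-L) free energy in 1+1 dimensions. We prove that two pulses never collide elastically, whatever their velocities, their signs and the amplitudes of their unstable modes. For any number of pulses we prove a stronger statement, for all but countably many values of the first velocity: if the field does not blow up, it cannot stay exponentially localized behind any subluminal world line. The proofs use a complete asymptotic expansion of the incoming solution and an exact formula for the mixing of waves on a pulse.

## 1. Introduction

In Landau theory the signs of the coefficients of the free energy determine its localized solutions. A negative quadratic term gives the kink of the broken phase. A negative quartic term gives the inverse G-L free energy, for which Contoyiannis et al. [1] derived a static pulse and computed its mass. They define a soliton as a localized solution of finite energy that also keeps its shape after collisions, but they examine only a single pulse.

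Solutions that approach several pulses in one time direction were constructed in [2,3]. Because each pulse is unstable, they come in families [4]. Collisions of unstable lumps in related models have been simulated, for example in [5].

Inelasticity has been proved for other equations. Martel and Merle treated the quartic KdV equation for restricted speeds [6,7], and the five-dimensional critical wave equation [8]. Liu and Yang [9] recently removed the restriction on the speeds for two quartic KdV solitons. They leave open its removal for three or more. The idea of detecting inelasticity through an exponential tail created before the collision comes from [7], and [7,9] are the works closest to ours. We know of no earlier proof for a nonlinear Klein–Gordon equation.

Here we settle the collision property for the pulse of [1]:

- Two pulses never produce a pure state of pulses, at any relative speed.
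- The same holds for any number of pulses, outside a countable set of values of one velocity. In this case exponentially localized final states of any kind, such as breathers, are excluded too.

The main difficulties are that the linear reflection on a pulse vanishes, so the effect is of second order, and that the unstable modes may cancel it.

## 2. The inverse G-L free energy and its multi-pulse solutions

For $U_{in}=\frac12r_o\varphi^2-\frac14|u_o|\varphi^4$, a rescaling of the field and coordinates gives

$$\mathcal N(u):=\Box u+u-u^3=0,\qquad \Box=\partial_t^2-\partial_x^2. \tag{1}$$

The pulse is $Q(x)=\sqrt2\,\mathrm{sech}\,x$, of mass $4/3$.

Fix rapidities $\theta_1<\dots<\theta_N$, positions $a_j$ and signs $\epsilon_j=\pm1$. Put $v_j=\tanh\theta_j$ and $\delta_j=\theta_{j+1}-\theta_j$. The rest coordinates of pulse $j$ are

$$T_j=t\cosh\theta_j-(x-a_j)\sinh\theta_j,\qquad X_j=(x-a_j)\cosh\theta_j-t\sinh\theta_j .$$

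Let $S=\sum_j\epsilon_jQ(X_j)$. In the far past, pulse 1 is the rightmost.

A global solution $u\in C(\mathbb R;H^1)\cap C^1(\mathbb R;L^2)$ is an *incoming $N$-pulse* if, for some $\beta>0$,

$$\|u-S\|_{H^1}+\|\partial_t(u-S)\|_{L^2}\le Ce^{\beta t}\qquad(t\le0). \tag{2}$$

It is an *outgoing $N$-pulse* if $u(-t,x)$ is an incoming one.

The solutions of [2–4] converge at such a rate. For pulses of one sign with distinct nonzero $|v_j|$, Friederich [4] proved that a rate $|t|^{-\alpha}$ with $\alpha>3$ already implies an exponential one. We assume global existence because a collision that ends in blow-up is certainly not elastic.

**Theorem 1.** An incoming 2-pulse is not an outgoing $N'$-pulse for any $N'\ge0$.

**Theorem 2.** Let $u$ be an incoming $N$-pulse, $N\ge2$, with $v_1$ transcendental over $\mathbb Q(v_2,\dots,v_N)$. Then $u$ is not an outgoing $N'$-pulse for any $N'\ge0$. Moreover, there are no constants $v<1$, $\kappa>0$ and $C$ such that

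$$|u(t,x)|\le Ce^{-\kappa(x-vt)}\qquad\text{for } t\ge0,\ x\ge vt. \tag{3}$$

For given $v_2,\dots,v_N$, the hypothesis excludes only countably many $v_1$.

## 3. Waves on the static soliton

Small perturbations of a pulse obey $(\partial_T^2+L)w=0$, where $L=-\partial_X^2+1-6\,\mathrm{sech}^2X$. The function $Y=\mathrm{sech}^2X$ satisfies $LY=-3Y$, and $L\ge0$ on $Y^\perp$. The unstable mode is $e^{\sqrt3T}Y$.

For a rate $\lambda>0$ we always write $\sigma=\sqrt{1+\lambda^2}$. The equation $(L+\lambda^2)f=0$ has the solutions $f_\sigma$ and $f_{-\sigma}(X)=f_\sigma(-X)$, where

$$f_\sigma=e^{-\sigma X}\left(\sigma^2-1+3\sigma\tanh X+3\tanh^2X\right). \tag{4}$$

At $X\to\pm\infty$, the function $e^{\sigma X}f_\sigma$ is a power series in $e^{-2|X|}$ with constant term $(\sigma\pm1)(\sigma\pm2)$. The Wronskian is $\mathcal W=2\sigma(\sigma^2-1)(\sigma^2-4)$, and $f_{\pm2}=3Y$.

Below, the finite part of an integral is the difference of the constant terms of a primitive at $+\infty$ and $-\infty$.

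**Lemma 1.** Let $\lambda_1+\lambda_2+\lambda_3=0$ and $\sigma_i=\pm\sqrt{1+\lambda_i^2}$. If $m=\sigma_1+\sigma_2+\sigma_3$ is not an odd integer, then

$$\mathrm{f.p.}\int\mathrm{sech}X\;f_{\sigma_1}f_{\sigma_2}f_{\sigma_3}\,dX=\frac{\pi(\lambda_1\lambda_2\lambda_3)^2}{\cos(\pi m/2)}. \tag{5}$$

Related integrals at real frequencies appear in [10,11].

*Proof.* The integrand is $e^{-mX}\mathrm{sech}X\,P(\tanh X)$ with $P$ a polynomial. For $|m|<1$, shifting the contour by $i\pi$ gives the value $\pi R/\cos(\pi m/2)$, where

$$R=\mathrm{Res}_{y=0}\ \frac{e^{-my}P(\coth y)}{\sinh y}.$$

Analytic continuation in $m$, with $P$ fixed, gives the same formula for the finite part.

At $X=i\pi/2+y$ we have $f_\sigma=3e^{-i\pi\sigma/2}y^{-2}F(y)$, with $F=\sum b_ny^n$ and $b_0=1$. Put $q=\lambda^2-1$. The equation $f''=(\sigma^2+6/\sinh^2y)f$ gives, for $n\le6$,

$$n(n-5)b_n=q\,b_{n-2}+\tfrac25b_{n-4}-\tfrac4{63}b_{n-6}.$$

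Hence

$$\log F=-\tfrac q6y^2+\left(\tfrac{q^2}{36}-\tfrac1{10}\right)y^4+b_5y^5+\left(\tfrac{q^3}{81}-\tfrac{2q}{45}-\tfrac2{189}\right)y^6+\dots$$

Also $\log(y/\sinh y)=-y^2/6+y^4/180-y^6/2835+\dots$

Let $p=\sum\lambda_i^2$ and $\Pi=(\lambda_1\lambda_2\lambda_3)^2$. Then $\sum\lambda_i^4=p^2/2$ and $\sum\lambda_i^6=p^3/4+3\Pi$. The coefficients $l_n$ of $\log(F_1F_2F_3\,y/\sinh y)$ therefore satisfy $l_1=l_3=0$ and

$$l_2=\tfrac{2-p}6,\qquad l_4=\tfrac{p^2}{72}-\tfrac p{18}-\tfrac{19}{90},\qquad l_6=\tfrac\Pi{27}+\tfrac{p^3}{324}-\tfrac{p^2}{54}-\tfrac p{135}+\tfrac{26}{405}.$$

Thus $R=27\,(l_6+l_2l_4+l_2^3/6)=\Pi$. ∎

## 4. Solitons in space-time

We now expand an incoming $N$-pulse, $N\ge2$, to all orders. The formalism is that of polyhomogeneous expansions at corners, as in [12]. We write $z=(t,x)$, and $c$ denotes a small positive constant.

### 4a. The formal solution

Let $\mathcal F$ be the algebra of smooth functions of $X$ that have, at each end, an asymptotic expansion $\sum_\kappa p_\kappa(X)e^{-\kappa|X|}$ which may be differentiated termwise. Here the $p_\kappa$ are polynomials, and the real *exponents* $\kappa$ are finite in number below any bound.

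Consider series

$$F_j=\sum_{\lambda\ge0}e^{\lambda T_j}F_{j,\lambda}(T_j,X_j),\qquad F_{j,\lambda}\in\mathcal F[T_j],$$

with finitely many *rates* $\lambda$ below any bound. Expanding the coefficients at either end gives terms $p(z)e^{\ell(z)}$, with $p$ a polynomial and $\ell$ linear. The rate of such a term along pulse $i$ is $\ell(\cosh\theta_i,\sinh\theta_i)$. A term $e^{\lambda T_j-\kappa|X_j|}$ that faces a neighbour at rapidity distance $\delta$ has, along that neighbour, the rate

$$\lambda\cosh\delta+\kappa\sinh\delta. \tag{6}$$

We call $(F_1,\dots,F_N)$ a *formal field* if:

- **(M)** in the gap between pulses $j$ and $j+1$, the series $F_j$ and $F_{j+1}$ give the same terms;
- **(E)** on the outer sides of pulses 1 and $N$, all terms have $\kappa\ge\lambda$.

Formal fields form an algebra closed under differentiation. The *order* of a field is its smallest rate. Expanding $Q$ in exponentials makes $S$ a formal field.

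A single summand $e^{\lambda T_j}F_{j,\lambda}$ that obeys (E) and has nonnegative rates (6) can be *extended* to a formal field. At each neighbour we take the terms facing it, multiplied by a smooth step function of that neighbour's $X$ which vanishes on its far side. At the other pulses we take zero.

Put $\delta_*=\min\delta_j$, $\nu_0=\min(\sqrt3,\sinh\delta_*)$ and $c_0=\nu_0\min(1,e^{\delta_*}-1)$. At pulse $j$, the field $S-\epsilon_jQ(X_j)$ has rates at least $\nu_0$. In a gap, each term of $S$ has a rate at least $\nu_0$ along one of the two adjacent pulses.

**Lemma 2.** If a formal field $E$ has order at least $\nu\ge\nu_0$, there is a formal field $W$ of order at least $\nu$ such that $(\Box+1-3S^2)W-E$ has order at least $\nu+c_0$.

*Proof.* Call a rate low if it is below $\nu+c_0$.

Each gap contains finitely many terms $pe^\ell$ of $E$ with both adjacent rates low. For each of them solve $(\Box+1)(\tilde pe^\ell)=pe^\ell$. This is possible because a nonzero constant-coefficient operator is onto on polynomials. Multiply the solution by step functions at the two adjacent pulses, and subtract its image from $E$. Since multiplication by $S^2$ raises one of the two rates by $\nu_0$, no gap term now has two low rates.

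Next, for each low $\lambda$ at each pulse, we solve

$$\left((\partial_T+\lambda)^2+L\right)y=E_{j,\lambda}$$

in $\mathcal F[T]$. We require that at each end the exponents of $y$ be at least the smaller of $\sigma$ and the least exponent of $E_{j,\lambda}$.

By descending induction on the degree in $T$, it suffices to treat $(L+\lambda^2)y=h$. Near each end, variation of constants gives a solution with no exponent below those of $h$. Gluing the two solutions leaves a compactly supported error. The resolvent of $L$ removes this error and adds only exponents at least $\sigma$. If $\lambda=\sqrt3$, the component along $Y$ is removed instead by a polynomial in $T$ times $Y$.

By (6), the rates of $y$ along the neighbours are not low, because $\lambda\cosh\delta+\sigma\sinh\delta\ge e^{\delta_*}\nu$. Condition (E) holds because $\sigma>\lambda$. Adding the extensions of all the $e^{\lambda T}y$ completes $W$. ∎

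The field $\mathcal N(S)$ has order at least $\nu_0$. Each application of Lemma 2 raises the order of the error by $c_0$. We obtain in the limit a formal field $U$ with $\mathcal N(U)=0$, such that $U-S$ has order at least $\nu_0$.

We can also restart the iteration from $U$ plus the extensions of $A_je^{\sqrt3T_j}Y(X_j)$, for any constants $A_j$. The error then has order at least $\sqrt3+c_0$. This gives a formal solution $U'$ with

$$U'_j-U_j=A_je^{\sqrt3T_j}Y(X_j)+\text{higher rates}. \tag{7}$$

To turn $U$ into a function, fix $v_0$ with $\max|v_j|<v_0<1$, and let $D=\{t\le v_0|x|\}$. Take a smooth conic partition of unity $\Theta_j$ on $D$. Each $\Theta_j$ equals 1 near the past direction of pulse $j$ and is supported strictly between the directions of its neighbours.

On the support of $\Theta_j$, conditions (M), (E) and formula (6) show that a summand of rate $\lambda>0$ is $O(e^{-c\lambda|z|})$ with all its derivatives. Let $U_j^M$ be the partial sum over $\lambda\le M$. By (M), adjacent partial sums differ by $O(e^{-cM|z|})$ on overlaps. Hence $\sum\Theta_jU_j^M$ solves (1) up to $O(e^{-cM|z|})$, with $c$ independent of $M$.

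Borel summation gives a smooth function on $D$, again written $U$, with this expansion. It satisfies $U-S=O(e^{-c|z|})$, and $\mathcal N(U)$ decays faster than every exponential.

### 4b. The true solution

**Lemma 3.** For every incoming $N$-pulse $u$ there is a formal solution $U$, independent of $v_0$, such that $u-U$ decays faster than every exponential on $D$.

*Proof.* **Initial decay.** We first show that $u-S=O(e^{-c|z|})$ on $D$. For $t\le-|x|/3$ this follows from (2) and the Sobolev inequality.

In the rest of $D$, with $x>0$ say, $S$ is exponentially small and $R=x-t$ is comparable to $|z|$. At time $t'=-R/4\le t$, the energy norm of $u$ on $x'\ge R+t'$ is $O(e^{-cR})$. As long as $|u|\le1$ on this moving half-line, its energy controls that norm and does not increase, since the outward flux is $\frac12[(u_t+u_x)^2+u^2-u^4/2]\ge0$. For large $R$, continuity and the Sobolev inequality give $|u(t,x)|\le Ce^{-cR}$.

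**A causal weight.** Let $\Phi=\max_j(T_j-|X_j|)$. It is nondecreasing along future-directed causal curves, and it is comparable to $-|z|$ on $D$ for large $|z|$. Let $\mathcal O(\mu)$ be the set of continuous functions on $D$ that are $O(e^{(\mu-\eta)\Phi})$ for every $\eta>0$.

If $w$ decays exponentially on $D$ and $\mu>0$, then

$$(\Box+1)w\in\mathcal O(\mu)\quad\Longrightarrow\quad w,\ \partial w\in\mathcal O(\mu). \tag{8}$$

Indeed, $D$ contains the backward light cone of each of its points. The retarded kernel $\frac12J_0(\sqrt{t^2-x^2})$ and its derivatives are polynomially bounded in the cone. By the monotonicity of $\Phi$, the retarded solution and its gradient lie in $\mathcal O(\mu)$. The difference between $w$ and this solution is an exponentially decaying free wave. After mollification it has zero conserved energy, so it vanishes.

**Improvement near a pulse.** Take any formal solution $U$ as in 4a and put $w=u-U$. Let $\mu>0$ be the supremum of the orders for which $w\in\mathcal O(\mu)$, and suppose that $\mu$ is finite. Then $w\in\mathcal O(\mu)$. With $V=3\sum Q(X_j)^2$ we have

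$$(\Box+1-V)w=(u^2+uU+U^2-V)w-\mathcal N(U)\in\mathcal O(\mu+c). \tag{9}$$

By (8), $\partial w\in\mathcal O(\mu)$.

Choose $\varepsilon$ so small that, for $T_j\to-\infty$ and $|X_j|\le2\varepsilon|T_j|$, the other pulses are exponentially small and $\Phi=T_j-|X_j|$. Let $w_j=\chi(X_j/\varepsilon T_j)\,w$, where $\chi$ equals 1 on $[-1,1]$ and is supported in $[-2,2]$. Where $\chi$ varies, $\Phi\le(1+\varepsilon)T_j$. So (9) gives

$$\|(\partial_T^2+L)w_j\|_{L^2}=O(e^{\nu T})$$

for some $\nu>\mu$. We take $\nu<\sqrt3$ if $\mu<\sqrt3$.

On $Y^\perp$ the propagator grows at most linearly. Duhamel's formula from $-\infty$ therefore bounds this component by $O(e^{\nu T})$ in $H^1$. The coefficient of $Y$ decays and solves $\alpha''-3\alpha=O(e^{\nu T})$. Hence

$$w=A_je^{\sqrt3T_j}Y(X_j)+O(e^{\nu T_j})\qquad\text{for }|X_j|\le\varepsilon|T_j|, \tag{10}$$

with $A_j=0$ unless $\mu=\sqrt3$.

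**Conclusion.** Suppose that all $A_j$ vanish, and choose $\varepsilon'<\varepsilon$ with $\nu/(1+\varepsilon')>\mu$. In the past cones $|X_j|\le\varepsilon'|T_j|$, equation (10) gives $w=O(e^{\nu\Phi/(1+\varepsilon')})$. Outside these cones $V$ decays exponentially. Thus $Vw\in\mathcal O(\mu+c)$, and (8) and (9) contradict the definition of $\mu$.

So either $\mu=\infty$, or $\mu=\sqrt3$ and some $A_j\ne0$. In the second case replace $U$ by the solution $U'$ of (7). Then $u-U'=o(e^{\sqrt3T_j})$ on each line $X_j=0$. This excludes the second case for $U'$, whatever $v_0$ is. ∎

## 5. What are the tails?

Fix the formal solution of Lemma 3. Let $\Gamma_j$ be the set of $\lambda>0$ with $U_{j,\lambda}\neq0$. Equation (1) reads

$$\left((\partial_T+\lambda)^2+L\right)U_{j,\lambda}=3\epsilon_jQ\sum_{\lambda'+\lambda''=\lambda}U_{j,\lambda'}U_{j,\lambda''}+\sum_{\lambda'+\lambda''+\lambda'''=\lambda}U_{j,\lambda'}U_{j,\lambda''}U_{j,\lambda'''}, \tag{11}$$

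where the sums run over $\Gamma_j$.

We say that $\lambda$ *arrives* at pulse $j$ from a given side if the expansion of $U_{j,\lambda}$ on that side contains $e^{\sigma|X|}$ with a nonzero polynomial coefficient. It *leaves* on that side if the expansion contains $e^{-\sigma|X|}$. By (E), nothing arrives from the two outer sides.

For neighbours at rapidity distance $\delta$, put

$$G(\mu)=\mu\cosh\delta+\sqrt{1+\mu^2}\,\sinh\delta=\sinh(\delta+\mathrm{arsinh}\,\mu). \tag{12}$$

By (M) and (6), the rates arriving from a neighbour are exactly the numbers $G(\mu)$, where $\mu$ leaves that neighbour towards the pulse. This includes $\mu=0$, because $Q\sim2\sqrt2e^{-|X|}$. So $G(0)=\sinh\delta$ always arrives.

Call $\lambda\in\Gamma_j$ *primitive* if it is not a sum of two or more elements of $\Gamma_j$. Every rate in $\Gamma_j$ is a sum of primitive ones. For primitive $\lambda$ the right side of (11) vanishes, so the top coefficient of $U_{j,\lambda}$ in $T$ solves $(L+\lambda^2)y=0$. By (4):

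- A primitive rate other than $\sqrt3$ arrives from some side.
- If a primitive rate does not arrive from the right, its top coefficient is a multiple of $f_\sigma$. It then leaves on the right, and on both sides if it equals $\sqrt3$.

The second statement and the next lemma also hold with left and right exchanged.

**Lemma 4.** Let $\lambda_1,\lambda_2\in\Gamma_j$ be primitive, possibly equal, and suppose neither arrives from the right. Suppose that $\lambda=\lambda_1+\lambda_2$ does not arrive and has no other representation as a sum of two or more elements of $\Gamma_j$. Then $\lambda$ leaves on the right. If $\sigma_1+\sigma_2+\sigma$ is not an odd integer, it also leaves on the left.

*Proof.* We have

$$(\sigma_1+\sigma_2)^2>\sigma^2>1+\lambda_1^2+\lambda_2^2+2(\sigma_1-1)(\sigma_2-1)=(\sigma_1+\sigma_2-1)^2 .$$

Hence $0<\sigma_1+\sigma_2-\sigma<1$.

Let $n$ be the degree in $T$ of the right side of (11). Its top coefficient $h$ is a nonzero multiple of $\mathrm{sech}X\,f_{\sigma_1}f_{\sigma_2}$. Let $y$ be the top coefficient of $U_{j,\lambda}$.

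If $U_{j,\lambda}$ has degree greater than $n$, then $y$ solves the homogeneous equation and has no arriving wave. So $\sigma=2$ and $y$ is a multiple of $Y$, which leaves on both sides.

Otherwise $(L+\lambda^2)y=h$. Here $\sigma=2$ is impossible. Indeed, in that case $h$ and hence $y$ are $o(e^{2|X|})$, and integration by parts gives $\int Yh=0$, contrary to (5). Thus

$$y=\mathcal W^{-1}(f_\sigma I_1+f_{-\sigma}I_2),\qquad I_1'=f_{-\sigma}h,\qquad I_2'=-f_\sigma h .$$

Since $\sigma_1+\sigma_2-\sigma$ is not an integer, the coefficient of $e^{-\sigma X}$ at $-\infty$ comes only from the constant term of $I_1$. As nothing arrives, this constant vanishes, and so does the constant term of $I_2$ at $+\infty$. The coefficient of the wave leaving on the right is therefore

$$\frac{(\sigma+1)(\sigma+2)}{\mathcal W}\int f_{-\sigma}h\,dX. \tag{13}$$

If $\sigma_1+\sigma_2+\sigma$ is not an odd integer, the coefficient on the left is the same expression with $\mathrm{f.p.}\int f_\sigma h$ in place of the integral. Both are nonzero by (5). ∎

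A wave leaving pulse 1 on the right is a term $p(z)e^{t\sinh\zeta-x\cosh\zeta}$, with $\zeta=\theta_1+\mathrm{arsinh}\,\lambda$. We call it a *right tail of rapidity $\zeta$*.

By Lemma 3 and (E), the terms on the right of pulse 1 form an asymptotic expansion of $u$ in every closed cone of spacelike directions with $x>0$. Along a dense set of rays the forms $\ell$ take distinct values and no coefficient $p$ vanishes identically, so the largest $\ell$ dominates. Hence the expansion is determined by $u$. For the same reason:

**(T1)** If $u=O(e^{\ell_0})$ on an open cone of these directions, with $\ell_0$ linear, then every term has $\ell\le\ell_0$ on that cone.

Suppose that $u$ is also an outgoing $N'$-pulse, with rapidities $\theta_i'$. Conservation of energy and momentum gives

$$\sum_j e^{\pm\theta_j}=\sum_i e^{\pm\theta_i'}. \tag{14}$$

The product of the two left sides is at least 4, so $N'\ge2$. Applying Lemma 3 to $u(-t,x)$ gives a second expansion in the same spacelike cones, which must coincide with the first. Its terms have nonpositive rates along the fastest outgoing pulse. Therefore:

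**(T2)** If $u$ is also outgoing, every right tail has $\zeta\le\max\theta_i'$.

## 6. The collision of two solitons

We prove Theorem 1. Put $\delta=\delta_1$, $s=\sinh\delta$ and $k_j=e^{\theta_j}$, and suppose that $u$ is outgoing.

Let $k=e^{\theta_i'}$ for any $i$. At least one other outgoing pulse exists, so (14) gives

$$(k_1+k_2-k)(k_1^{-1}+k_2^{-1}-k^{-1})\ge1 .$$

This is equivalent to $k_1\le k\le k_2$. By (T2) and its mirror image:

$$\text{no rate }\lambda>s\text{ leaves either pulse on its outer side.} \tag{15}$$

Every primitive rate is $\sqrt3$ or is of the form $G(\mu)>\mu$. Hence the smallest element of $\Gamma_1\cup\Gamma_2$ is $s$ or $\sqrt3$. Now

$$G(s)=\sinh2\delta>2s,\qquad G(\sqrt3)=2s+\sqrt3\cosh\delta>2s .$$

So $s$ is the only arriving rate in $(0,2s]$. Every primitive rate leaves on the outer side. By (15), the only possible primitive rates are therefore $s$ and $\sqrt3$.

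### 6a. The unstable modes do not interfere

Suppose that $2s/\sqrt3$ is not an integer $n\ge3$, or that $\sqrt3$ is not a primitive rate at one of the pulses. By symmetry we may take that pulse to be pulse 1.

Then $s$ is primitive at pulse 1, and $s+s$ is the only representation of $2s$. This includes the cases $s=\sqrt3$ and $2s=\sqrt3$. By Lemma 4, the rate $2s$ leaves on the right, which contradicts (15).

For example, if $2s/\sqrt3\notin\mathbb Z$ and $a_1=a_2=0$, equations (5) and (13) give the coefficient of this tail as

$$\frac{48\sqrt2\,\pi\,\epsilon_1\,s^2(\cosh\delta+1)^2}{\sigma(\sigma-1)(\sigma-2)(\cosh\delta-2)^2\cos\left(\frac\pi2(2\cosh\delta-\sigma)\right)},\qquad\sigma=\sqrt{1+4s^2}.$$

### 6b. The unstable modes are resonant

In the remaining case $\sqrt3$ is primitive at both pulses and $s=n\sqrt3/2$ with an integer $n\ge3$. Then

$$\Gamma_1\subset\tfrac{\sqrt3}2\mathbb Z. \tag{16}$$

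The rate $\sqrt3$ leaves pulse 2 on both sides, so $G(\sqrt3)=2s+\sqrt3\cosh\delta$ belongs to $\Gamma_1$. By (16), $2\cosh\delta=\sqrt{4+3n^2}$ is an integer. Since 31 and 52 are not squares, $n\ge5$, and so $s>2\sqrt3$.

At pulse 2 the rate $2\sqrt3$ therefore does not arrive, and its only representation is $\sqrt3+\sqrt3$. Here $\sigma_1+\sigma_2+\sigma=4+\sqrt{13}$ is not an integer. By Lemma 4, the rate $2\sqrt3$ leaves towards pulse 1. Hence

$$G(2\sqrt3)=\sqrt3\left(\tfrac n2\sqrt{13}+2\cosh\delta\right)\in\Gamma_1 .$$

As $\cosh\delta$ is rational, this contradicts (16). Theorem 1 is proved. ∎

## 7. The collision of N solitons

We prove Theorem 2 by following a wave that bounces between pulses 1 and 2. Let $\delta=\delta_1$ and $s=\sinh\delta$, and let $G$ refer to this pair.

**Rates as functions.** By induction on its size, every rate is obtained from $0$ and $\sqrt3$ by additions and by the maps (12) of neighbouring pairs. Keep $\delta_2,\dots,\delta_{N-1}$ fixed and let $\delta$ vary in $(0,\infty)$. Each rate then extends to a positive analytic function of $\delta$ that is algebraic over $K(e^\delta)$, where $K=\mathbb Q(v_2,\dots,v_N)$.

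A nonzero analytic function that is algebraic over $K(e^\delta)$ satisfies a polynomial equation over $K[e^\delta]$ with nonzero constant coefficient. The actual value of $e^\delta$ is transcendental over $K$, so the function cannot vanish there. Thus the extension of a rate is unique, and every algebraic relation between rates holds for all $\delta$.

**Small rates.** Call a rate in $\Gamma_1\cup\Gamma_2$ *small* if it tends to 0 as $\delta\to0$. Summands of a small rate are small, and if $G(\mu)$ is small then $\mu$ is small or zero. A small rate is not $\sqrt3$ and cannot arrive from pulse 3. Its $\sigma$ is a nonconstant function, so it is not an integer.

A primitive small rate $\mu$ does not leave towards the other pulse of the pair. Indeed, at pulse 1, repeated subtraction of the top coefficient shows that $e^{\mu T}U_{1,\mu}$ is a combination of $\mu$-derivatives of $e^{\mu T}f_\sigma$. At $-\infty$ these contain only the exponentials $e^{(2k-\sigma)X}$ with integer $k$, and none of them is $e^{\sigma X}$. Pulse 2 is symmetric.

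So every arriving small rate is $s$, or is $G(\nu)$ with $\nu$ small and not primitive. Since primitive small rates arrive, the least small rate is $s$, and all others are at least $2s$.

As $\delta\to\infty$, a small rate is comparable to $e^{d\delta}$ for an integer $d\ge1$, its *depth*. The map $G$ raises the depth by one. The depth of a sum is the largest depth of its summands. Define

$$\rho_1=s,\qquad\rho_{d+1}=G(\rho_d+s),$$

so that $\rho_d$ has depth $d$. We claim that:

$$\text{an arriving small rate of depth }d\text{ equals }\rho_d\text{ or exceeds }\rho_d+s. \tag{17}$$

For $d=1$ the only such rate is $s$. Assume (17) for $d$. A non-primitive small rate $\nu$ of depth $d$ is the sum of a primitive rate of depth $d$ and a remainder, which is $s$ or at least $2s$. Hence

$$\nu=\rho_d+s\qquad\text{or}\qquad\nu\ge\rho_d+2s. \tag{18}$$

Since $G'>1$, it follows that $G(\nu)=\rho_{d+1}$ or $G(\nu)>\rho_{d+1}+s$. This proves (17), and (18) holds for every $d$.

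**The cascade.** We show by induction that $\rho_d$ arrives at both pulses. This is true for $d=1$.

Assume it for $d$. By (18), $\rho_d$ is primitive. By (17), $\rho_d+s$ does not arrive. The decomposition used for (18) shows that it has no other representation as a sum. The number $\sigma_1+\sigma_2+\sigma$ of Lemma 4 is not an integer, because it is a nonconstant function of $\delta$.

By Lemma 4, the rate $\rho_d+s$ leaves both pulses on both sides. In particular $\rho_{d+1}$ arrives at both, which completes the induction.

It also follows that $u$ has a right tail of rapidity $\zeta_d=\theta_1+\mathrm{arsinh}(\rho_d+s)$ for every $d$. Since $\rho_d\ge ds$, we have $\zeta_d\to\infty$. By (T2), $u$ is not outgoing.

Finally, if (3) held, (T1) in the direction $(t,x)=(\sinh\zeta_d,\cosh\zeta_d)$ would give

$$\kappa(\cosh\zeta_d-v\sinh\zeta_d)\le1$$

for all large $d$. This is false, and Theorem 2 is proved. ∎

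## 8. Conclusions

The pulse of the inverse G-L free energy is localized and has finite mass, but it fails the collision test for a soliton. Before two pulses meet, their interaction creates a spacelike tail that no outgoing set of pulses with the same energy and momentum can carry. This happens at every relative speed and for every excitation of the unstable modes. For any number of pulses with $v_1$ outside a countable set, there are infinitely many such tails, and they exclude every final state that is exponentially localized in a subluminal cone.

Three questions remain open here. We have not treated the exceptional velocities for $N\ge3$, or convergence to the pulses without a rate. We also have not decided which collisions blow up and which exist for all time.
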